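# The simple modules of affine Hecke algebras in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classification of the simple modules of an affine Hecke algebra in odd, very good characteristic is the same as in characteristic zero. This holds for every root datum and for all parameters other than 1, roots of unity included. It extends the Ariki–Mathas theorem (Vignéras' conjecture) from $GL_n$ to all types.

## Introduction

Over $\mathbb C$, the simple modules of affine Hecke algebras were classified by Kazhdan–Lusztig [KL] and Ginzburg [CG]. The $\ell$-modular representation theory of $p$-adic groups requires the same classification over $\overline{\mathbb F}_\ell$, where the parameter $q$ is always a root of unity. One expects the answer to be the complex one, taken at a root of unity of the same order.

For $GL_n$ this was conjectured by Vignéras and proved by Ariki–Mathas [AM], using the representation theory of $\widehat{\mathfrak{sl}}_e$. To our knowledge the problem has remained open in the other types when $q$ is a root of the Poincaré polynomial. We solve it for all types and for unequal parameters.

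Let $k$ be an algebraically closed field of characteristic $\ell>0$. Let $K$ be an algebraic closure of the fraction field of the Witt vectors of $k$, with valuation ring $\mathcal O$ and Teichmüller lift $[\,\cdot\,]:k^\times\to\mathcal O^\times$. Let $H_k$ be an affine Hecke algebra with lattice $X$ and Weyl group $W$. Lifting its parameters gives algebras $H_{\mathcal O}$ and $H_K$.

**Theorem A.** *Suppose that $\ell$ is odd and very good, and that the parameters are non-degenerate (for equal parameters, this means $q\neq1$). Let $t\in\operatorname{Hom}(X,k^\times)$. The decomposition matrix from the simple $H_K$-modules with central character $W[t]$ to the simple $H_k$-modules with central character $Wt$ is square and unitriangular. In particular, these two sets are in canonical bijection.*

**Theorem B.** *Let $G$ be a split connected reductive $p$-adic group with residue field $\mathbb F_q$. Let $\ell\nmid q(q-1)$ be odd and very good, and let $\zeta\in\mathbb C$ be a root of unity whose order is that of $q$ modulo $\ell$. The irreducible smooth $\overline{\mathbb F}_\ell$-representations of $G$ with non-zero Iwahori-fixed vectors are in bijection with the simple $H_{\mathbb C}(\zeta)$-modules whose central character has finite order prime to $\ell$.*

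When $G$ has connected centre, the latter modules are labelled by Deligne–Langlands triples $(s,N,\rho)$ [CG, Theorem 8.6.12]. Theorem B thus gives such a labelling modulo $\ell$.

**Theorem C.** *For each root datum there is a bound, independent of the parameters and of $t$, such that the matrix of Theorem A is the identity for all $\ell$ above this bound.*

Non-degeneracy cannot be dropped: for $q=1$ and $t=1$ we would be comparing $KW$ with $kW$. We prove nothing for $\ell=2$ or for primes which are not very good, and we do not compute the entries below the diagonal.

Our method is that of Bowman [Bo]. He lifts the parameters of a cyclotomic Hecke algebra to a *charge*, which determines a larger diagrammatic algebra. Pulling strands as far as they will go makes this algebra triangular, and a Schur functor carries the result back to the Hecke algebra. We do this for an arbitrary root system, pulling towards a base point of our choice. The freedom to change both the charge and the base point drives the proof.

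**Antecedents.**

- *Independence of the field.* For finite Hecke algebras this is due to Geck–Rouquier [GR] and Geck; see [GJ]. In [Bo] it is imported from [AM]. For affine Hecke algebras, Xi [Xi] treats equal parameters which are not roots of the Poincaré polynomial. In characteristic zero, roots of unity are studied by Grojnowski [Gr] and, in type $B$, by Varagnolo–Vasserot [VV].
- *Weighted algebras.* These were introduced by Webster [W1]. Versions for general root systems appear in [W2] and [Li]. Section 2 adapts these constructions, and Proposition 2.4 is a form of the isomorphisms of Lusztig [Lu] and Brundan–Kleshchev [BK].
- *Other borrowed ideas.* The nearest-point argument is a relative of the Langlands classification. The use of two opposite such classifications goes back to Evens–Mirković [EM]. The complex in Section 5 is a graded form of Kato's duality complex [Ka].

## 1. Affine Hecke algebras and decomposition matrices

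### 1.1. The algebras

Let $(X,R,Y,R^\vee)$ be a reduced root datum. Give $V=Y\otimes\mathbb R$ a rational $W$-invariant inner product. Throughout, $\ell$ is odd and very good for $R$. By [He] this implies:

$$X/\mathbb ZR_1\text{ and }Y/\mathbb ZR_1^\vee\text{ have no }\ell\text{-torsion, for every }R_1\subseteq R.\tag{1.1}$$

In particular, non-proportional roots stay non-proportional in $X\otimes k$.

For $\alpha\in R$ we choose, $W$-invariantly, $N_\alpha=1-q_\alpha e^\alpha$ with $q_\alpha\in k^\times$. If $\alpha\in2X$ we may instead choose $N_\alpha=(1-a_\alpha e^{\alpha/2})(1-b_\alpha e^{\alpha/2})$ and put $q_\alpha=-a_\alpha b_\alpha$. This is the three-parameter type $C$. We call the terms $1-ce^\mu$ in these expressions **factors**. The parameters are **non-degenerate** if $q_\alpha\ne1$ in the first case, and $a_\alpha^2\neq 1\neq b_\alpha^2$ in the second. We always assume this.

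The algebra $H_k$ is the subalgebra of $k(X)\rtimes W$ generated by $k[X]$ and the elements

$$T_\alpha=q_\alpha+\frac{N_\alpha}{1-e^\alpha}(s_\alpha-1),\qquad\alpha\text{ simple}.$$

It has the Iwahori–Matsumoto presentation $H_{\rm aff}\rtimes\Omega$ [Lu]. Here $H_{\rm aff}$ is the Hecke algebra of an affine Coxeter group, and $\Omega$ is a finitely generated abelian group without $\ell$-torsion. The parameters of $H_{\rm aff}$ are the $q_\alpha$, together with $-a_\alpha/b_\alpha$ in the three-parameter case.

Fix $t$ and put $R_t=\{\alpha\mid t(\alpha)=1\}$. The stabiliser of $t$ is $W_t=W(R_t)\rtimes\Gamma$, where $\Gamma$ embeds in the torsion of $Y/\mathbb ZR^\vee$ [St]. Thus $\Gamma$ is an $\ell'$-group, and it is trivial if $X$ is the weight lattice.

A factor $1-ce^\mu$ is **active** if $c\,t(\mu)=1$. By non-degeneracy, $\mu$ is then not proportional to any root in $R_t$. The points $t$ and $[t]$ have the same stabiliser and the same active factors.

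Let $S$ be the symmetric algebra of $X$ over $\mathcal O$, $K$ or $k$, according to context. Let $\widehat S$ be its completion at the origin.

**Lemma 1.1.** *The completion of $\mathcal O[X]$ at the augmentation ideal is $W$-equivariantly isomorphic to $\widehat S$, in such a way that $1-e^\mu$ is a unit multiple of $\mu$ for each factor $1-ce^\mu$.*

*Proof.* We follow [BR]. The module $X\otimes\mathcal O$ is the direct sum of $X^W\otimes\mathcal O$ and the weight lattices $P_j\otimes\mathcal O$ of the components of $R$. Send each $\lambda$ in a basis of $X^W$ to $e^\lambda-1$.

Let $\Pi_j$ be the set of weights of the natural representation in classical type, and the set of roots in exceptional type. The map
$$y\mapsto\sum_{\lambda\in\Pi_j}y(\lambda)(e^\lambda-1)$$
on $(P_j\otimes\mathcal O)^*$ is equivariant. Its linear part is invertible because $\ell$ is odd and very good. We obtain an equivariant isomorphism which is the identity on linear terms.

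Finally, $e^{\mu/2}-e^{-\mu/2}$ is negated by $s_\mu$ and has linear term $\mu$. It is therefore a unit multiple of $\mu$. ∎

### 1.2. Decomposition matrices

Write $\overline L$ for the reduction of a lattice in $L$. We call a decomposition matrix **unitriangular** if there are a bijection $\pi$, from the simple modules over $K$ to those over $k$, and a total order such that

$$[\overline L]=[\pi L]+\sum_{L'<L}d_{LL'}[\pi L'].$$

The bijection $\pi$ is then unique, since it gives the only non-zero term of the determinant.

**Lemma 1.2.** *Let a finite $\ell'$-group $\Gamma$ act on an $\mathcal O$-algebra $B$. If the decomposition matrix of $B$ is unitriangular, then so is that of $B\rtimes\Gamma$.*

*Proof.* By uniqueness, $\pi$ is $\Gamma$-equivariant. The partial order generated by the non-zero $d_{LL'}$ is $\Gamma$-invariant.

A simple module $L$ extends projectively to its stabiliser $\Gamma_L$, with a cocycle whose values are $\ell'$-roots of unity. The simple modules above $L$ are the $\operatorname{Ind}_{\Gamma_L}^\Gamma(L\otimes\rho)$, where $\rho$ is irreducible with the inverse cocycle.

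Since $\pi L$ occurs once in $\overline L$, it extends with the reduced cocycle. Reduction is a bijection on the $\rho$. The reduction of $\operatorname{Ind}(L\otimes\rho)$ therefore consists of $\operatorname{Ind}(\pi L\otimes\overline\rho)$ and of modules lying above smaller orbits. ∎

## 2. Weighted Hecke algebras

### 2.1. The definition and the basis

A **datum** $D=(R',\mathcal H)$ consists of a root subsystem $R'\subseteq R$, with Weyl group $W'$, and a finite $W'$-stable multiset $\mathcal H$ of affine functions $h=\mu_h-\kappa_h$ on $V$. Each $\mu_h\in X$ must be a root or half a root, and must not be proportional to any element of $R'$.

The zero sets of the $h$ are the **hyperplanes**, and they cut $V$ into **chambers**. The zero sets of the roots of $R'$ are the **walls**. For generic points $\xi,\xi'$, put

$$c(\xi,\xi')=\prod_{h(\xi)<0<h(\xi')}\mu_h,$$

and let $d(\xi,\xi')$ be the number of walls separating them. The nil Hecke algebra $NH$ is generated by $S$ and the operators $\partial_\beta=\beta^{-1}(1-s_\beta)$, for $\beta\in R'$ positive.

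**Definition 2.1.** Let $\operatorname{Hom}(\xi,\xi')$ be the set of elements $\sum_{w\in W'}f_ww\in NH$ such that
$$f_w\in c(w\xi,\xi')\,S[\beta^{-1}:\beta\in R']\quad\text{for all }w.$$
This depends only on the chambers of $\xi$ and $\xi'$. The algebra $\mathbb A=\mathbb A(D)$ is the direct sum of these spaces over all pairs of chambers.

The spaces are closed under composition because $c(\xi,\xi'')$ divides $c(\xi,\xi')c(\xi',\xi'')$. Each $w\in W'$ is an isomorphism $\xi\to w\xi$.

Call a generic path **taut** if it crosses each hyperplane and each wall at most once. For such a path $\gamma$, let $\psi_\gamma$ be the product, taken along $\gamma$, of:

- $\mu_h$ for each passage from $h<0$ to $h>0$;
- $\partial_\beta$ for each crossing of the wall $\beta=0$.

Each term is a morphism, hence so is $\psi_\gamma$.

**Proposition 2.2.** *For each $w\in W'$ choose a taut path $\gamma_w$ from $w\xi$ to $\xi'$. The elements $\psi_{\gamma_w}w$ form a basis of $\operatorname{Hom}(\xi,\xi')$, both as a left and as a right $S$-module.*

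*Proof.* Expand each $\partial_\beta$. Choosing the term $s_\beta$ reflects the initial part of the path and removes a wall crossing. Hence

$$\psi_{\gamma_w}w=\frac{c(w\xi,\xi')}{\prod\beta}\,w+\sum_{d(y\xi,\xi')<d(w\xi,\xi')}f_y\,y,\tag{2.1}$$

where the product runs over the walls separating $w\xi$ from $\xi'$. So these elements are independent.

If the $\mu_h$ are omitted, they become the standard basis of $NH$, up to signs and multiplication by group elements. Take $\sum f_yy\in\operatorname{Hom}(\xi,\xi')$, and choose $w$ with $f_w\neq0$ and $d(w\xi,\xi')$ maximal. Then $f_w\prod\beta\in S$. By (1.1) the $\mu_h$ are coprime to the roots in $R'$, so $c(w\xi,\xi')$ divides $f_w\prod\beta$ in $S$. Subtract the corresponding multiple of (2.1) and continue. By triangularity, a left basis is also a right basis. ∎

It follows that $\mathbb A_K$ and $\mathbb A_k$ are obtained from $\mathbb A_{\mathcal O}$ by base change.

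We grade $\mathbb A$ by putting $X$ in degree 2 and shifting $\operatorname{Hom}(\xi,\xi')$ by $\#\{h\mid h(\xi)>0\}-\#\{h\mid h(\xi')>0\}$. Then crossing an element of $\mathcal H$ has degree $1$, and crossing a wall has degree $-2$.

Unless they are projective, our modules are finite-dimensional with $X$ acting nilpotently. As $\mathbb A$ is finite over the central subalgebra $S^{W'}$, there are finitely many simple modules. Each has a grading, unique up to shift. We write $M(\xi)$ for the summand of $M$ at the chamber of $\xi$.

### 2.2. Local algebras

For $\eta\in V$, the **local datum** $D_\eta$ consists of the roots of $R'$ and the elements of $\mathcal H$ which vanish at $\eta$. Its Weyl group is the stabiliser $W'_\eta$. Its chambers correspond to the chambers of $D$ adjacent to $\eta$.

Let $e_\eta$ be the idempotent of these chambers. Using paths near $\eta$, we see that $\mathbb A_\eta=\mathbb A(D_\eta)$ is a graded subalgebra of $e_\eta\mathbb Ae_\eta$. Put
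$$r_\eta M=e_\eta M,\qquad i_\eta N=\mathbb Ae_\eta\otimes_{\mathbb A_\eta}N.$$

**Proposition 2.3.** *The functor $i_\eta$ is exact, and*
$$(i_\eta N)(\xi)=\bigoplus_{u\in W'/W'_\eta}\psi_uu\otimes N(u^{-1}\xi).$$
*Here $\psi_u$ comes from any taut path from $u\eta+\varepsilon(\xi-u\eta)$ to $\xi$, with $\varepsilon>0$ small.*

*Proof.* In Proposition 2.2, choose paths which stay near $u\eta$ until they reach $u\eta+\varepsilon(\xi-u\eta)$ and then follow the path of $\psi_u$. These are taut, because the second part crosses nothing passing through $u\eta$. This writes the morphisms from chambers adjacent to $\eta$ into $\xi$ as a direct sum of projective right $\mathbb A_\eta$-modules, one for each $u$. ∎

### 2.3. Charges and the Hecke algebra

A **charge** assigns a positive integer $\kappa$ to each $W$-orbit of factors. The **charged datum** $\mathbf D$ has $R'=R_t$, and has one function $\mu-\kappa$ for each active factor $1-ce^\mu$. Setting every $\kappa$ to zero gives the datum $\mathbf D^0$.

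Let $\mathsf e$ be the idempotent of those chambers of $\mathbf D$ which contain $N\xi$ for some generic $\xi$ and all $N\gg0$. By Definition 2.1,
$$\mathbb A(\mathbf D^0)=\mathsf e\,\mathbb A(\mathbf D)\,\mathsf e.$$
The **Schur functor** is $M\mapsto\mathsf eM$.

**Proposition 2.4.** *The completion of $H_{\mathcal O}$ at $W[t]$ is Morita equivalent to the completion of $\mathbb A_{\mathcal O}(\mathbf D^0)\rtimes\Gamma$, compatibly with base change to $K$ and $k$. The analogous equivalence holds over any algebraically closed field containing $k$.*

*Proof.* By Lemma 1.1, the completion of $\mathcal O[X]$ is $\bigoplus_{t'\in Wt}\widehat S\,1_{t'}$. Fix a regular dominant point $\xi_0$. For $u,u'\in W$, map
$$1_{u'^{-1}t}\,\widehat H\,1_{u^{-1}t}\longrightarrow\operatorname{Frac}(\widehat S)\rtimes W_t,\qquad x\mapsto u'xu^{-1},$$
and regard the image as a space of morphisms $u\xi_0\to u'\xi_0$. The idempotents $1_{t'}$ give the elements of $W_t$.

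Let $\alpha$ be simple and put $\beta=u\alpha$. There are two cases.

- If $t(\beta)\neq1$, the denominator of $T_\alpha$ is a unit. Modulo the completed $\mathcal O[X]$, the element $T_\alpha$ gives a unit multiple of $N_{-\beta}$ from $u\xi_0$ to $us_\alpha\xi_0$. This is a unit multiple of $c(u\xi_0,us_\alpha\xi_0)$.
- If $t(\beta)=1$, then $N_\beta$ is a unit, and $T_\alpha-q_\alpha$ gives a unit multiple of $\partial_\beta$.

So the image is generated by $\widehat S$, $W_t$ and the crossings between adjacent Weyl chambers of $R$. Minimal galleries are taut. By Proposition 2.2, the image is the whole of the completed crossed product. ∎

Let $H_J$ be the Levi subalgebra generated by the lattice and the $T_\alpha$ with $\alpha\in J$. When $\Gamma=1$, the proof shows that restriction to $H_J$ corresponds to a direct sum of functors $r_\eta$, where the stabiliser of $\eta$ in $W$ is conjugate to $W_J$.

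**Example 2.5.** Take $R=A_1$, $q=-1$ and $t(\alpha)=-1$. The hyperplanes $\alpha=\pm\kappa$ cut the line into three chambers, and each supports one simple module. The Schur functor kills the middle one. The other two give one-dimensional modules of $H$.

## 3. Pulling towards a base point

Let $D$ be a datum, and work over $K$ or $k$. The **support** of a module $M$ is the union of the closed chambers on which $M$ is non-zero. It is $W'$-stable.

Fix a **base point** $b\in V^{W'}$. Let $\operatorname{Irr}_\eta(D)$ be the set of simple modules for which $\eta$ is a point of the support nearest to $b$.

**Theorem 3.1.** *The nearest points in the support of a simple module form one $W'$-orbit. The functor $r_\eta$ gives a bijection $\operatorname{Irr}_\eta(D)\to\operatorname{Irr}_\eta(D_\eta)$.*

*Proof.* Let $L\in\operatorname{Irr}_\eta(D)$, and let $\eta'\ne\eta$ be at the same distance from $b$ as $\eta$. A straight path from near $\eta'$ to near $\eta$ passes through a point strictly closer to $b$. Its element $\psi$ therefore factors through a chamber outside the support, and kills $L$.

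Now use straight paths in Proposition 2.2. If $\eta'\notin W'\eta$, every morphism from a chamber at $\eta'$ to a chamber at $\eta$ kills $L$. Since $L$ is simple, $\eta'$ is not in the support. This proves the first claim.

In the same way $e_\eta\mathbb Ae_\eta=\mathbb A_\eta\oplus I$, where $I$ is spanned by the basis elements with $w\notin W'_\eta$. The space $I$ kills every module in $\operatorname{Irr}_\eta(D)$. Thus $r_\eta L$ is simple over $\mathbb A_\eta$, and it determines $L$. Its support is a cone with vertex $\eta$ which agrees with the support of $L$ near $\eta$. Hence $r_\eta L\in\operatorname{Irr}_\eta(D_\eta)$.

Conversely, let $N\in\operatorname{Irr}_\eta(D_\eta)$. Its support is a cone with vertex $\eta$, so $\eta$ is its only point at distance at most $|\eta-b|$ from $b$. By Proposition 2.3, the support of $i_\eta N$ has no point closer to $b$ than $\eta$, and $r_\eta i_\eta N=N$. Some composition factor of $i_\eta N$ therefore lies in $\operatorname{Irr}_\eta(D)$ and restricts to $N$. ∎

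## 4. The decomposition matrix of the charged algebra

We now choose the charge. The Schur elements of a finite irreducible Weyl group are products of a monomial, powers of bad primes, and cyclotomic polynomials in non-trivial monomials in the parameters or their square roots [GP, Chapters 10 and 11].

Replace each factor $1-ce^\mu$ by $1-cv^{-\kappa}e^\mu$, where $v$ is an indeterminate. Choose the charge so that all these non-trivial monomials, for all finite parabolic subalgebras of $H_{\rm aff}$, involve $v$. This only requires avoiding finitely many linear equations.

**Lemma 4.1.** *For each $\eta$, the algebra $\mathbb A(\mathbf D_\eta)$ has at most as many simple modules over $k$ as over $K$.*

*Proof.* Let $F$ be an algebraic closure of $k(v)$, and let $H_F$ be the deformed Hecke algebra. The Schur elements of its finite parabolic subalgebras $H_I$ are non-zero, so these are semisimple [GP, Theorem 7.4.7].

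We first show that $H_F$ has finite global dimension, as in [OS]. For an irreducible affine Coxeter system, consider the standard complex with terms
$$\bigoplus_IH_{\rm aff}\otimes_{H_I}H_{\rm aff},$$
where $I$ runs over the proper subsets of the generators. Filter it by the length of the minimal coset representative $w$. For $w\ne1$, the graded piece is the acyclic complex of subsets of the non-empty set of ascents of $w$. So the complex is a projective bimodule resolution of $H_{\rm aff}$. Tensor products, and the crossed product with $\Omega$, preserve finite global dimension.

We may take $\eta$ to be rational. At the point $tv^\eta$, the roots with value 1 and the active factors are exactly those of $\mathbf D_\eta$. By Proposition 2.4, the simple $\mathbb A_F(\mathbf D_\eta)$-modules have finite projective dimension. The same then holds over $k$. Hence the graded Cartan matrix $C_k$ is invertible over $\mathbb Q((z))$.

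Homogeneous idempotents lift from $k$ to $\mathcal O$, and the spaces of homomorphisms between the lifted projectives are free. Decomposing these projectives over $K$ gives a factorisation $C_k=M'C_KM$. The inequality follows by comparing ranks. ∎

**Theorem 4.2.** *Let $D$ be $\mathbf D$ or one of its local data. The decomposition matrix of $\mathbb A(D)$ is unitriangular. For every base point, $L$ and $\pi L$ have the same nearest points.*

*Proof.* A local datum of a local datum is again a local datum. We use induction on $|\mathcal H|$.

If $\mathcal H=\varnothing$, then $\mathbb A=NH$. By (1.1) and Demazure's theorem [De], this is a matrix algebra over $S^{W'}$, and the result is clear.

Suppose that $\mathcal H\ne\varnothing$. Let $Z$ be the intersection of all the hyperplanes, which may be empty. Fix a base point $b\notin Z$. The origin is one such point, since charges are non-zero.

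A composition factor of $\overline L$ has support inside that of $L$. So the decomposition matrix is block triangular with respect to distance from $b$, with a diagonal block for each orbit of nearest points $\eta$. By Theorem 3.1, this block equals the corresponding block for $D_\eta$. If $\eta\notin Z$, then $D_\eta$ has fewer hyperplanes, and the block is unitriangular by induction. This completes the proof when $Z=\varnothing$.

Now let $Z\neq\varnothing$. Every support contains $Z$, so only one block remains. It belongs to the projection $\eta_0$ of $b$ onto $Z$. This point is $W'$-fixed, so $D=D_{\eta_0}$ and Lemma 4.1 applies to $D$. Write $U_K$ and $U_k$ for the rows and columns of the remaining block. These are the simple modules supported in the half-space
$$\{\xi\mid(\eta_0-b,\xi-\eta_0)\ge0\}.$$
The other blocks are square, so Lemma 4.1 gives $|U_k|\le|U_K|$.

Repeat the argument with the base point $b'=2\eta_0-b$. This reverses the half-space. No non-zero module is supported in both half-spaces, so each $L\in U_K$ lies in one of the unitriangular blocks for $b'$. These blocks attach to $L$ a composition factor $\pi'L$ of $\overline L$. The map $\pi'$ is injective, and the submatrix with rows $U_K$ and columns $\pi'U_K$ is unitriangular.

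Since supports shrink, $\pi'U_K\subseteq U_k$. The inequality above forces equality. So the last block is unitriangular too.

The bijection $\pi$ is unique, hence independent of $b$, and it preserves the blocks for every $b\notin Z$. If $b\in Z$, then $b$ is the nearest point of every support. ∎

## 5. Duality and the index

It remains to show that the Schur functor kills corresponding modules over $K$ and over $k$. We prepare for this by studying the data $D=\mathbf D^0_\eta$, which we call **Levi data**. All their hyperplanes pass through the origin.

Call a Levi datum **rigid** if every $\mu_h$ lies in the span of $R'$. In this case let $R_1,R_2,\dots$ be the irreducible components of $R\cap\operatorname{span}R'$. Let $V_j\subseteq V$ be the span of $R_j^\vee$. The subsystem $R_j'=R'\cap R_j$ has full rank in $R_j$. The **index** of $R_j$ is

$$\iota_j=\#\{h\in\mathcal H\mid\mu_h\in\operatorname{span}R_j\}-|R'_j|.$$

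Let $\mathcal G(D)$ be the Grothendieck group of graded modules. It is free over $\mathbb Z[z^{\pm1}]$, where $z$ is the grading shift.

**Proposition 5.1.** *Let $D$ be rigid and suppose that $\iota_j\ne0$. If $M\in\mathcal G(D)$ satisfies $r_\eta M=0$ for all non-zero $\eta\in V_j$, then $M=0$.*

*Proof.* Consider the cones $F$ of the Coxeter fan of $R_j$. Write $i_F$ and $r_F$ for the functors at a point in the relative interior of $F$. For a graded module $L$, put
$$C_p(L)=\bigoplus_Fi_Fr_FL,$$
summed over the $p$-dimensional cones in the closed dominant chamber of $R'_j$. Thus $C_0(L)=L$. Passing from a cone to a facet gives a natural map $x\otimes m\mapsto x\otimes m$. With the usual simplicial signs, these maps form a complex of graded modules.

We compute its homology at a generic point $\xi$. For any cone $F$ of the fan, let $F\circ\xi$ be the Weyl chamber of $R_j$ reached by moving slightly from $F$ towards $\xi$. We keep the components of $\xi$ outside $V_j$ fixed throughout. For each Weyl chamber $E$, fix a taut element $\psi_E$ from $E$ to $\xi$. By Proposition 2.3,
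$$C_p(L)(\xi)=\bigoplus_{\dim F=p}\psi_{F\circ\xi}\otimes L(F\circ\xi),$$
where $F$ now runs over all cones of the fan.

Filter this by $E=F\circ\xi$. Order the chambers first by $d(E,\xi)$, and then by the number of root hyperplanes of $R_j$ separating $E$ from $\xi$. Let $F'$ be a facet of $F$, and put $E'=F'\circ\xi$.

- If $E'=E$, the corresponding component of the differential is $\pm1$ on $L(E)$.
- Otherwise $E'$ lies on a minimal gallery from $E$ to $\xi$. By (2.1), $\psi_E$ is then $\psi_{E'}$ times a morphism local at $F'$, plus terms with smaller $d$. So this component lowers the filtration.

The cones with $F\circ\xi=E$ correspond to the sets of facets of $E$ which do not separate $E$ from $\xi$. The graded piece at $E$ is therefore acyclic, unless $E$ is opposite to $\xi$. In that case it is $\psi_E\otimes L(E)$, placed in the top degree $n=\dim V_j$, and $\deg\psi_E=\iota_j$.

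It follows that the operator
$$\Theta=\sum_p(-1)^{n-p}[C_p]$$
on $\mathcal G(D)$ sends the class of a module to the class of a module. It multiplies graded dimensions by $z^{\iota_j}$ and negates the $V_j$-component of $\xi$.

For simple $L$, the module $\Theta^{2m}L$ thus has graded dimension $z^{2m\iota_j}\dim_zL$. The grading shifts of its composition factors stay within a bounded distance of $2m\iota_j$. On the other hand, our hypothesis gives $\Theta M=(-1)^nM$. Hence $M=\Theta^{2m}M$ for all $m$, and so $M=0$. ∎

**Lemma 5.2.** *If $\iota_j=0$, then $R_j$ has type $B$, $C$, $D$ or $G_2$, and $t$ takes only the values $\pm1$ on $R_j$. In type $G_2$, the component of the datum is isomorphic to a datum of type $C_2$.*

*Proof.* Since $R_j'$ has full rank, the Borel–de Siebenthal classification applies. After conjugation, $t(\alpha)=\omega^{n(\alpha)}$ on $R_j$. Here $n(\alpha)$ is the coefficient in $\alpha$ of a fixed simple root, $m$ is its coefficient in the highest root, and $\omega$ has order $m$.

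The active roots of a given length, if there are any, form one non-zero class modulo $m$. If $m=1$ there are no active factors, so $\iota_j<0$. This covers type $A$. In types $B$, $C$ and $D$ we have $m\le2$.

The table lists the exceptional cases with $m\geq2$, in the form
$$R'_j\ \bigl(|R'_j|\ ;\ \text{possible non-zero numbers of active roots}\bigr).$$

| $R_j$ | Cases |
|---|---|
| $G_2$ | $A_2\,(6;3)$, $A_1A_1\,(4;4,8)$ |
| $F_4$ | $B_4\,(32;16)$, $C_3A_1\,(20;12,16,28)$, $A_2A_2\,(12;9,18)$, $A_3A_1\,(14;6,8,12,18,20)$ |
| $E_6$ | $A_5A_1\,(32;40)$, $A_2A_2A_2\,(18;27)$ |
| $E_7$ | $D_6A_1\,(62;64)$, $A_7\,(56;70)$, $A_5A_2\,(36;45)$, $A_3A_3A_1\,(26;32,36)$ |
| $E_8$ | $D_8\,(112;128)$, $E_7A_1\,(128;112)$, $A_8\,(72;84)$, $E_6A_2\,(78;81)$, $D_5A_3\,(52;60,64)$, $A_7A_1\,(58;56,70)$, $A_4A_4\,(40;50)$, $A_5A_2A_1\,(38;36,40,45)$ |

The only zero index occurs in $G_2$, with $R'_j=\{\pm\beta_1,\pm\beta_2\}$ and exactly one active root length. The active roots are then $\frac12(\pm\beta_1\pm\beta_2)$ or $\frac12(\pm\beta_1\pm3\beta_2)$. As $\ell>3$, rescaling coordinates gives the datum of type $C_2$ with roots $\pm2\epsilon_1,\pm2\epsilon_2$ and functions $\pm\epsilon_1\pm\epsilon_2$. ∎

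## 6. The Schur functor and the simple modules

Components of index zero occur only when a parameter equals $-1$. For these we use two published results.

**(I)** *Suppose that $X$ is the weight lattice and that each $N_\alpha$ has one factor. Then $H_K/[H_K,H_K]$ is spanned by the images of the proper Levi subalgebras $H_J$ and of the subalgebras $H_I\rtimes\Omega_I$.* Here $H_I$ is a finite parabolic subalgebra and $\Omega_I$ is the stabiliser of $I$ in $\Omega$. This is due to He–Nie. Minimal length elements span the cocentre, and those of finite order lie in the second kind of subalgebra [HN1]. The others are congruent to elements of the first kind [HN2].

**(II)** *For finite Hecke algebras of types $A$ and $B$ with $q\ne1$, over any field, the simple modules are labelled by the Kleshchev partitions and bipartitions. The decomposition matrix of the Specht modules is unitriangular on these labels* [AM, Ar].

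The labels in (II) depend only on multiplicative relations among the parameters, and the Teichmüller lift preserves these. So the decomposition matrix from $K$ to $k$ is unitriangular in types $A$ and $B$. The same holds in type $D$ by Lemma 1.2. Indeed, the type $D$ algebra is Morita equivalent to the crossed product by $\mathbb Z/2$ of the type $B$ algebra with second parameter 1.

**Proposition 6.1.** *For every Levi datum $D$, the reduction map $\mathcal G(D)_K\to\mathcal G(D)_k$ is injective.*

*Proof.* We use induction on $|R'|+|\mathcal H|$. The case $R'=\mathcal H=\varnothing$ is trivial. Let $M$ lie in the kernel. By induction, $r_\eta M=0$ whenever $D_\eta\ne D$.

*Case 1: $D$ is not rigid.* There is then a non-zero $b\in V^{W'}$ orthogonal to the intersection $Z$ of the hyperplanes. Suppose that $M\ne0$. Choose a simple module occurring in $M$ whose support is as close to $b$ as possible, and let $\eta$ be a nearest point.

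By Theorem 3.1, $r_\eta M\ne0$. Hence $\eta\in Z$, and so $\eta=0$. Every simple module occurring in $M$ is therefore supported in the half-space $(b,\xi)\le0$. The same holds with $-b$ in place of $b$, which is impossible.

*Case 2: $D$ is rigid and some $\iota_j\ne0$.* As $R'_j$ has full rank, $D_\eta\ne D$ for all non-zero $\eta\in V_j$. So $M=0$ by Proposition 5.1.

*Case 3: $D$ is rigid and every $\iota_j=0$.* By Lemma 5.2, we may suppose that all the $R_j$ have type $B$, $C$ or $D$. Their Cartan matrices are invertible over $\mathcal O$. We can therefore split off a central polynomial algebra and replace $X$ by the weight lattice of $\bigsqcup_j R_j$.

Extend $t$ from the root lattice to this weight lattice. Give the active root lengths the parameter $-1$, and the others any parameter different from $\pm1$. No half-root factor is lost in doing so, because the long roots of a type $C$ component lie in $R'$. By Proposition 2.4, $\mathbb A(D)$ describes the modules of this new Hecke algebra at $t$, and $\Gamma=1$.

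The kernel is saturated over $\mathbb Z[z^{\pm1}]$. If it is non-zero, we may thus choose $M$ to remain non-zero when the grading is forgotten. The restrictions of this virtual module to all proper Levi subalgebras vanish, by induction.

Its restriction to each $H_I\rtimes\Omega_I$ has zero reduction. Here $H_I$ is a tensor product of algebras of types $A$, $B$ and $D$, and $\Omega_I$ is a 2-group. By (II) and Lemma 1.2, this restriction is zero as well.

By (I), the character of $M$ is zero. Characters of simple modules are linearly independent, so we have a contradiction. ∎

*Proof of Theorem A.* Let $\pi$ be the bijection of Theorem 4.2 for $\mathbb A(\mathbf D)$. The simple $\mathbb A(\mathbf D^0)$-modules are the non-zero modules $\mathsf eL$ with $L$ simple.

If $\mathsf e\,\pi L\ne0$, then $\mathsf eL\ne0$, because $\pi L$ is a composition factor of $\overline L$. By Proposition 6.1, $\mathbb A(\mathbf D^0)$ has at most as many simple modules over $K$ as over $k$. Hence
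$$\mathsf eL\ne0\iff\mathsf e\,\pi L\ne0.$$
The decomposition matrix of $\mathbb A(\mathbf D^0)$ is thus a principal submatrix of that of $\mathbb A(\mathbf D)$, and so it is unitriangular. Now apply Lemma 1.2 and Proposition 2.4. ∎

*Proof of Theorem B.* An Iwahori subgroup has pro-order prime to $\ell$. Taking fixed vectors therefore gives a bijection between the representations in question and the simple modules of the Iwahori–Hecke algebra over $k=\overline{\mathbb F}_\ell$. This algebra is $H_k$ for the dual root datum, with all parameters equal to $q\ne1$.

Choose an isomorphism $K\cong\mathbb C$ taking $[q]$ to $\zeta$. The points $[t]$ are exactly the points of finite order prime to $\ell$. The result follows from Theorem A. ∎

*Proof of Theorem C.* For a fixed root datum, only finitely many pairs $(\mathbf D^0,\Gamma)$ occur. By Proposition 2.2, each algebra $\mathbb A(\mathbf D^0)\rtimes\Gamma$ is defined over $\mathbb Z[1/N]$, where $N$ is the product of 2 and the primes which are not very good.

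Its simple modules factor through the quotient by the positive-degree part of $S^{W_t}$, which is finite over $\mathbb Z[1/N]$. In characteristic zero they are defined over a number field, and they remain absolutely simple modulo all but finitely many primes. For the other primes, $\overline L=\pi L$. ∎

## References

- [Ar] S. Ariki, *On the classification of simple modules for cyclotomic Hecke algebras of type G(m,1,n) and Kleshchev multipartitions*, Osaka J. Math. 38 (2001).
- [AM] S. Ariki and A. Mathas, *The number of simple modules of the Hecke algebras of type G(r,1,n)*, Math. Z. 233 (2000).
- [BR] P. Bardsley and R. Richardson, *Étale slices for algebraic transformation groups in characteristic p*, Proc. London Math. Soc. 51 (1985).
- [Bo] C. Bowman, *The many integral graded cellular bases of Hecke algebras of complex reflection groups*, Amer. J. Math. 144 (2022).
- [BK] J. Brundan and A. Kleshchev, *Blocks of cyclotomic Hecke algebras and Khovanov–Lauda algebras*, Invent. Math. 178 (2009).
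- [CG] N. Chriss and V. Ginzburg, *Representation theory and complex geometry*, Birkhäuser, 1997.
- [De] M. Demazure, *Invariants symétriques entiers des groupes de Weyl et torsion*, Invent. Math. 21 (1973).
- [EM] S. Evens and I. Mirković, *Fourier transform and the Iwahori–Matsumoto involution*, Duke Math. J. 86 (1997).
- [GJ] M. Geck and N. Jacon, *Representations of Hecke algebras at roots of unity*, Springer, 2011.
- [GP] M. Geck and G. Pfeiffer, *Characters of finite Coxeter groups and Iwahori–Hecke algebras*, Oxford, 2000.
- [GR] M. Geck and R. Rouquier, *Centers and simple modules for Iwahori–Hecke algebras*, Progr. Math. 141 (1997).
- [Gr] I. Grojnowski, *Representations of affine Hecke algebras (and affine quantum $GL_n$) at roots of unity*, Int. Math. Res. Not. (1994).
- [HN1] X. He and S. Nie, *Minimal length elements of extended affine Weyl groups*, Compos. Math. 150 (2014).
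- [HN2] X. He and S. Nie, *P-alcoves, parabolic subalgebras and cocenters of affine Hecke algebras*, Selecta Math. 21 (2015).
- [He] S. Herpel, *On the smoothness of centralizers in reductive groups*, Trans. Amer. Math. Soc. 365 (2013).
- [Ka] S.-I. Kato, *Duality for representations of a Hecke algebra*, Proc. Amer. Math. Soc. 119 (1993).
- [KL] D. Kazhdan and G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).
- [Li] W. Liu, *Knizhnik–Zamolodchikov functor for degenerate double affine Hecke algebras: algebraic theory*, Represent. Theory 26 (2022).
- [Lu] G. Lusztig, *Affine Hecke algebras and their graded version*, J. Amer. Math. Soc. 2 (1989).
- [OS] E. Opdam and M. Solleveld, *Homological algebra for affine Hecke algebras*, Adv. Math. 220 (2009).
- [St] R. Steinberg, *Torsion in reductive groups*, Adv. Math. 15 (1975).
- [VV] M. Varagnolo and E. Vasserot, *Canonical bases and affine Hecke algebras of type B*, Invent. Math. 185 (2011).
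- [W1] B. Webster, *Rouquier's conjecture and diagrammatic algebra*, Forum Math. Sigma 5 (2017).
- [W2] B. Webster, *Koszul duality between Higgs and Coulomb categories $\mathcal O$*, arXiv:1611.06541.
- [Xi] N. Xi, *Representations of affine Hecke algebras and based rings of affine Weyl groups*, J. Amer. Math. Soc. 20 (2007).
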